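\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Bp}{\mathcal{B}_p}
\newcommand{\re}{\operatorname{Re}}

\title{The Scope of the B\'ekoll\`e-Bonami Theorem\\ on Pseudoconvex Domains of Finite Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct bounded pseudoconvex domains in $\C^n$, $n\ge3$, with real-analytic boundary, on which the Bergman projection is bounded on $L^p$ only for $p=2$. This settles the $L^p$ regularity problem for finite type domains in the negative. It also shows that the B\'ekoll\`e-Bonami theorem fails on these domains for every exponent and every doubling quasi-metric. On McNeal's simple domains, by contrast, we prove that the B\'ekoll\`e-Bonami condition is necessary as well as sufficient, with no further hypothesis, and we find the optimal exponent in the lower bound for the norm.
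\end{abstract}

\section{Introduction}

B\'ekoll\`e and Bonami \cite{Bek,BB} characterized the weights $\sigma$ for which the Bergman projection $\PP$ of the unit ball is bounded on $L^p_\sigma$. Their condition is that of Muckenhoupt, imposed only on those non-isotropic balls that reach the boundary. It makes sense on any bounded domain $\Omega$ with a quasi-metric $d$ on $\overline\Omega$ for which Lebesgue measure $\mu$ is doubling. Throughout, a weight is locally integrable and almost everywhere positive, $B(w,R)=\{z\in\Omega:d(z,w)<R\}$, and $\sigma(E)=\int_E\sigma\,d\mu$.

\begin{definition}
Let $1<p<\infty$ and $\sigma'=\sigma^{-1/(p-1)}$. The class $\Bp$ associated to $d$ consists of the weights with $\sigma,\sigma'\in L^1(\Omega)$ and
$$[\sigma]_{\Bp}:=\sup_{B=B(w,R);\ R>d(w,b\Omega)}\frac{\sigma(B)}{\mu(B)}\left(\frac{\sigma'(B)}{\mu(B)}\right)^{p-1}<\infty.$$
\end{definition}

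By a \emph{finite type domain} we mean a smoothly bounded pseudoconvex domain of finite D'Angelo type. It is \emph{simple} if it is strongly pseudoconvex, convex, decoupled, or contained in $\C^2$. Huo, Wagner and Wick \cite[Theorem 1.2]{HWW1} proved that on a simple domain, with McNeal's quasi-metric, $\PP$ is bounded on $L^p_\sigma$ for every $\sigma\in\Bp$. Gan, Hu and Khan \cite{GHK} treated the convex case independently. Sharp upper bounds for the strong and weak norms were obtained in \cite{HWW2} and \cite{CNSW}. The converse is proved in \cite{HWW1} for strongly pseudoconvex domains. For the other simple domains it is obtained there under two additional assumptions: a lower bound for the kernel, and the integrability of $\sigma$ and $\sigma'$.

One would like to know that a $\Bp$ condition characterizes boundedness on every finite type domain. The case $\sigma=1$ is the $L^p$ regularity problem for finite type domains, Problem 3 in Zeytuncu's survey \cite{Zsurvey}. Positive answers are known for simple domains \cite{Mc94b} and some other classes, such as domains with locally diagonalizable Levi form \cite{CD}. Our principal result is that the general statement is false. Write $z=(z_1,\tilde z,z_n)$ with $\tilde z\in\C^{n-2}$.

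\begin{theorem}\label{main}
Let $n\ge 3$. The set
$$\Omega=\{z\in\C^n:\ |z_1|^8+|z_1|^4|\tilde z|^2+|\tilde z|^8+|z_n|^2<1\}$$
is a complete Reinhardt finite type domain with the following properties.
\begin{enumerate}
\item If $1<p<\infty$ and $p\ne2$, then $\PP$ is not bounded on $L^p(\Omega)$, nor even from $L^p(\Omega)$ to $L^{p,\infty}(\Omega)$.
\item Let $d$ be any quasi-metric on $\overline\Omega$ for which $(\Omega,d,\mu)$ is a space of homogeneous type. For every $1<p<\infty$, including $p=2$, there is $\sigma\in\Bp$ such that $\PP$ is not bounded on $L^p_\sigma(\Omega)$.
\end{enumerate}
\end{theorem}

This also answers Problem 2 of \cite{Zsurvey}, which asks whether the range of boundedness can reduce to $\{2\}$ on a smoothly bounded pseudoconvex domain. The classical examples of $L^p$ irregularity are not pseudoconvex \cite{Bar}, not smooth \cite{Z13}, or of infinite type \cite{BS}.

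The failure can occur with only one weakly pseudoconvex point, at which the domain agrees to any prescribed order with a convex and decoupled one.

\begin{theorem}\label{onepoint}
Let $L$ be a positive integer and $\psi(z_3)=(1-z_3)^L$. Then
$$\Omega_L=\{z\in\C^3:\ |z_1|^8+|z_2|^8+|z_3|^2+|\psi|^2|z_1|^4|z_2|^2+|\psi|^{12}(|z_1|^2+|z_2|^2)<1\}$$
is a finite type domain, strongly pseudoconvex except at $(0,0,1)$, and conclusions 1 and 2 of Theorem \ref{main} hold for it.
\end{theorem}

We can also say how much integrability is lost, with bounds that match asymptotically in the dimension.

\begin{theorem}\label{loss}
Let $n\ge3$, $2<q<\infty$ and $q\le r\le\infty$.
\begin{enumerate}
\item If $(n-1)(\frac12-\frac1q)>\frac12-\frac1r$, then $\PP:L^r\to L^q$ is unbounded on some finite type domain in $\C^n$.
\item If $(n+1)(\frac12-\frac1q)<\frac12-\frac1r$, then $\PP:L^r\to L^q$ is bounded on every finite type domain in $\C^n$.
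\end{enumerate}
\end{theorem}

Thus the projection of a bounded function lies in $L^q$ when $q<2+\frac2n$, but need not when $q>2+\frac2{n-2}$. Part 2 is a routine consequence of \cite{BC} and is included for comparison.

On simple domains we prove the full characterization. Let $K$ be the Bergman kernel and $\PP^+$ the integral operator with kernel $|K|$.

\begin{theorem}\label{iff}
Let $\Omega$ be a simple domain, $1<p<\infty$, and $\sigma$ a weight. The following are equivalent:
\begin{enumerate}
\item $\sigma\in\Bp$;
\item $\PP^+$ is bounded on $L^p_\sigma(\Omega)$;
\item $\PP$ is bounded on $L^p_\sigma(\Omega)$;
\item $\PP$ is bounded from $L^p_\sigma(\Omega)$ to $L^{p,\infty}_\sigma(\Omega)$.
\end{enumerate}
Moreover,
\begin{equation}\label{lower}
[\sigma]_{\Bp}^{1/(2p)}\lesssim\|\PP\|_{L^p_\sigma\to L^{p,\infty}_\sigma}.
\end{equation}
If $K$ has a zero in $\Omega\times\Omega$, the exponent $1/(2p)$ cannot be increased, even with the strong norm on the right.
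\end{theorem}

Simple domains whose kernel has zeros exist \cite{Boas86}, so the exponent is optimal for the class. With the strong norm, \eqref{lower} was proved in \cite[Theorem 1.3]{HWW2} for strongly pseudoconvex Reinhardt domains. On general strongly pseudoconvex domains it was proved there for small balls, and the averages over the whole domain were left open.

Testing $\PP$ on monomials and comparing moments is a known route to unboundedness; see \cite{Dos,Z13}. The domain in Theorem \ref{main} is an asymmetric relative of Herbort's example \cite{Her} of logarithmic growth of the kernel. The failure of bounded solvability of $\bar\partial$ on finite type domains is the subject of a recent preprint of Du \cite{Du}, which we do not use. Theorem \ref{onepoint} conflicts with a statement in the preprint \cite{KR}; see Remark \ref{hext}.

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. The constant may depend on the domain and the exponents, but not on weights, points or scales. Conjugate exponents are marked with a prime. Operator norms of $\PP$ are computed on functions that also belong to $L^2(\Omega)$.

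\section{Background and Definitions}

Let $A^2(\Omega)$ be the Bergman space and $\delta(z)$ the Euclidean distance from $z$ to $b\Omega$. A bounded pseudoconvex domain with smooth real-analytic boundary is of finite type \cite{DF,DA}. This is the only fact in this section needed for the counterexamples.

\begin{theorem}\label{known}
Let $\Omega$ be a finite type domain.
\begin{enumerate}
\item $K$ extends smoothly to $\overline\Omega\times\overline\Omega$ minus the boundary diagonal.
\item Let $U'\Subset U''$ be Euclidean balls. If $g$ and $\bar\partial g$ are square integrable on $\Omega$ and $\bar\partial g=0$ on $\Omega\cap U''$, then
$$\sup_{\Omega\cap U'}|g-\PP g|\le C_{U',U''}\|\bar\partial g\|_{L^2(\Omega)}.$$
\item $\PP$ is bounded on $L^2(\Omega,\delta^{-s}d\mu)$ for $0\le s<1$.
\end{enumerate}
\end{theorem}

Part 1 is Kerzman's theorem \cite{Ker,Boas87}. Part 2 follows from Kohn's formula $g-\PP g=\bar\partial^*N\bar\partial g$, the pseudolocal estimates for the $\bar\partial$-Neumann operator $N$ \cite{KN,Cat87}, and the Sobolev lemma. Part 3 is proved in \cite{BC} for $s$ below the Diederich-Forn\ae ss index, which equals $1$ on finite type domains \cite{Cat84,Sib}.

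On a simple domain, $d$ denotes McNeal's quasi-metric, taken symmetric and bounded on all of $\overline\Omega$. In particular $\Omega$ is itself one of the balls in the definition of $[\sigma]_{\Bp}$. Put $V(z,r)=\mu(B(z,r))$.

\begin{theorem}\label{mcneal}
Let $\Omega$ be a simple domain. Then $V(z,2r)\lesssim V(z,r)$, and the following hold near $b\Omega$.
\begin{enumerate}
\item \emph{(Geometry)} $d(z,b\Omega)\approx\delta(z)$, $\ d(z,w)\lesssim|z-w|$, and $V(z,r)\lesssim r^2$.
\item \emph{(Diagonal)} $K(z,z)\approx V(z,\delta(z))^{-1}$.
\item \emph{(Smoothness)} There are $C_0,\kappa>0$ such that $d(z,w)\ge C_0d(z,z')$ implies
$$|K(z,w)-K(z',w)|\lesssim\left(\frac{d(z,z')}{d(z,w)}\right)^\kappa\frac1{V(z,d(z,w))}.$$
\end{enumerate}
\end{theorem}

For doubling and parts 1 and 3, see \cite{Mc94b} and \cite[Section 2]{HWW1}. Part 1 reflects the fact that a small ball of radius $r$ is comparable to a polydisc with normal radius $r$ and tangential radii $r\lesssim\tau_j\lesssim1$. Part 2 is proved in \cite{Hor} for strongly pseudoconvex domains, in \cite{Cat89} for $\C^2$, in \cite{Mc91} for decoupled domains, and in \cite{Mc94a,NP} for convex domains. We assume no lower bound for $K$ off the diagonal.

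\section{The Insufficiency of the $\Bp$ Condition in General}

The idea is to find two polydiscs in $\Omega$ with the same center and very different volumes, each of which computes the same Taylor coefficient at nearly the least possible $L^2$ cost. The projection must then move mass from one to the other.

Let $\Omega$ be a bounded domain and $c\in\Omega$. Call a nonempty open set $E$ \emph{centered at $c$} if it is invariant under the rotations of each coordinate about $c$ and lies in a polydisc with center $c$ that is contained in $\Omega$. Given a multi-index $\gamma$, put
$$e(z)=(z-c)^\gamma,\qquad I(E)=\int_E|e|^2\,d\mu,\qquad \Lambda u=\frac{\partial^\gamma u(c)}{\gamma!}.$$

\begin{lemma}\label{two}
Let $E$ and $F$ be centered at $c$, and suppose that $\sup_G|e|^2\le A\,I(G)/\mu(G)$ for $G=E,F$. Then for $1\le r\le\infty$, $1<q<\infty$ and every nonzero $h\in A^2(\Omega)$,
$$\|\PP\|_{L^r\to L^{q,\infty}}\ge\frac{Q}{Aq'}\,\mu(E)^{\frac12-\frac1r}\mu(F)^{\frac1q-\frac12},\qquad\text{where}\quad Q=\frac{|\Lambda h|^2\sqrt{I(E)I(F)}}{\|h\|_{L^2}^2}.$$
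\end{lemma}

\begin{proof}
Let $f_G=e\chi_G/I(G)$. Expand $u\in A^2(\Omega)$ in its Taylor series at $c$ and integrate first in the angular variables. This gives $\langle u,f_G\rangle=\Lambda u$. Hence $\PP f_E$ and $\PP f_F$ both equal the element of $A^2(\Omega)$ that represents $\Lambda$, and
$$\langle\PP f_E,f_F\rangle=\|\Lambda\|^2\ge|\Lambda h|^2/\|h\|_{L^2}^2.$$
By hypothesis $|f_G|\le A^{1/2}(I(G)\mu(G))^{-1/2}\chi_G$. Since $\int_F|g|\,d\mu\le q'\mu(F)^{1-1/q}\|g\|_{L^{q,\infty}}$ for any $g$, we also have
$$\langle\PP f_E,f_F\rangle\le\frac{Aq'}{\sqrt{I(E)I(F)}}\,\mu(E)^{\frac1r-\frac12}\mu(F)^{\frac12-\frac1q}\,\|\PP\|_{L^r\to L^{q,\infty}}.$$
Comparing the two displays proves the lemma.
\end{proof}

We need two elementary computations in the variables $(z_1,\tilde z)$. Let $\ell=n-2$ and let $a\ge2$ be an integer. First, the polydisc
$$\Delta(X,Y)=\{(z_1,\tilde z):\ |z_1|^2<X/3,\ \ |z_j|^2<Y/(3\ell)\text{ for }2\le j\le n-1\}$$
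satisfies
\begin{equation}\label{poly}
\operatorname{vol}\Delta(X,Y)\approx XY^\ell,\qquad\int_{\Delta(X,Y)}|z_1|^{2(a\ell-1)}\approx(X^aY)^\ell.
\end{equation}
Second, let $J(T)$ be the integral of $|z_1|^{2(a\ell-1)}$ over $\{|z_1|<1,\ |\tilde z|<1,\ |z_1|^{2a}|\tilde z|^2<T\}$. For all $T>0$,
\begin{equation}\label{J}
J(T)\approx\int_0^1x^{a\ell-1}\min\{1,Tx^{-a}\}^\ell\,dx\lesssim T^\ell\left(1+\log^+\frac1T\right).
\end{equation}
Here $x=|z_1|^2$, and for $T<1$ the integral is split at $x=T^{1/a}$.

\begin{proposition}\label{family}
Let $a\ge2$ and $m\ge a+2$ be integers, and put
$$\phi=|z_1|^{2m}+|z_1|^{2a}|\tilde z|^2+|\tilde z|^{2m},\qquad\alpha=\frac1m+\ell\Big(1-\frac am\Big),\qquad\beta=\frac{m-1}{am}+\frac\ell m.$$
Then $\Omega_{a,m}=\{\phi+|z_n|^2<1\}$ is a finite type domain. On it, for $1\le r\le\infty$, $1<q<\infty$ and all integers $k\ge4$,
\begin{equation}\label{growth}
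\|\PP\|_{L^r\to L^{q,\infty}}\gtrsim\frac1{\log k}\,k^{(1+\alpha)(\frac12-\frac1q)-(1+\beta)(\frac12-\frac1r)},
\end{equation}
with a constant independent of $k$. The same holds with $\alpha$ and $\beta$ interchanged.
\end{proposition}

\begin{proof}
The polynomial $\phi+|z_n|^2$ is a sum of squared moduli of monomials. It is therefore plurisubharmonic, and its radial derivative is positive away from the origin. So $\Omega_{a,m}$ is a bounded pseudoconvex complete Reinhardt domain with smooth real-analytic boundary, and hence of finite type.

Let $t=1/k$ and
$$(X_1,Y_1)=\big(t^{\frac1m},\,t^{1-\frac am}\big),\qquad(X_2,Y_2)=\big(t^{\frac{m-1}{am}},\,t^{\frac1m}\big).$$
For $j=1,2$ we have $X_j^aY_j=t$, $X_j^m\le t$ and $Y_j^m\le t$. Thus $\phi<t$ on $\Delta(X_j,Y_j)$, and the polydisc $\Delta(X_j,Y_j)\times\{|z_n|^2<1-t\}$ lies in $\Omega_{a,m}$. It follows that the sets
$$E_j=\Delta(X_j,Y_j)\times\{1-2t<|z_n|^2<1-t\}$$
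are centered at $0$.

Take $h=e=z_1^{a\ell-1}z_n^k$, so that $\Lambda h=1$. On $E_j$ we have $|z_n|^{2k}\approx1$. By \eqref{poly},
$$\mu(E_1)\approx t^{1+\alpha},\qquad\mu(E_2)\approx t^{1+\beta},\qquad I(E_1)\approx I(E_2)\approx t^{\ell+1},$$
and $\sup_{E_j}|e|^2\approx X_j^{a\ell-1}\approx I(E_j)/\mu(E_j)$. With $s=1-|z_n|^2$, estimate \eqref{J} gives
$$\|h\|_{L^2}^2\le\pi\int_0^1(1-s)^kJ(s)\,ds\lesssim\int_0^1\exp(-ks)\,s^\ell\Big(1+\log\frac1s\Big)ds\lesssim t^{\ell+1}\log k.$$
So Lemma \ref{two} applies with $A\approx1$ and $Q\gtrsim1/\log k$. The choice $(E,F)=(E_2,E_1)$ gives \eqref{growth}, and the opposite choice gives the other estimate.
\end{proof}

The next lemma passes from unweighted $L^4$ to weighted $L^2$. It uses the iteration of Rubio de Francia \cite{RdF}.

\begin{lemma}\label{extrap}
Let $\Omega$ be a bounded domain on which $\PP$ is not bounded on $L^4$, and let $(\Omega,d,\mu)$ be a space of homogeneous type. Then $\PP$ is unbounded on $L^2_\sigma$ for some $\sigma\in\mathcal B_2$.
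\end{lemma}

\begin{proof}
Since $L^4\subset L^2$, the closed graph theorem gives $f\in L^4$ with $\PP f\notin L^4$. By the converse of H\"older's inequality there is a nonnegative $g\in L^2$ with $\int|\PP f|^2g\,d\mu=\infty$. Adding a constant, we may assume $g\ge1$.

Let $M$ be the uncentered maximal operator over all $d$-balls, let $C$ be its norm on $L^2$, and put
$$\sigma=\sum_{j=0}^\infty(2C)^{-j}M^jg.$$
Then $\sigma\in L^2$, $\sigma\ge g\ge1$ and $M\sigma\le2C\sigma$. Hence $\sigma$ and $\sigma^{-1}$ are integrable, and $\sigma(B)/\mu(B)\le2C\operatorname{ess\,inf}_B\sigma$ for every ball $B$. Thus $\sigma\in\mathcal B_2$. Finally, $f\in L^2_\sigma$ by the Cauchy-Schwarz inequality, while $\PP f\notin L^2_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The domain is $\Omega_{2,4}$, for which $\alpha-\beta=(2\ell-1)/8\ge1/8$. Proposition \ref{family} with $r=q=p$ yields
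$$\|\PP\|_{L^p\to L^{p,\infty}}\gtrsim\frac{k^{\frac18|\frac12-\frac1p|}}{\log k}.$$
Letting $k\to\infty$ proves part 1. For part 2, take $\sigma=1$ when $p\neq2$, and use Lemma \ref{extrap} when $p=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onepoint}]
Let $\rho$ be the polynomial in the definition of $\Omega_L$. It is a sum of squared moduli of holomorphic functions, which include $z_3$, $\psi^6z_1$ and $\psi^6z_2$. These three are local coordinates where $z_3\ne1$. So $\rho$ is plurisubharmonic, and strictly so where $z_3\neq1$. The only boundary point with $z_3=1$ is $(0,0,1)$.

If $(z_1,z_2)\ne0$, then $z_1\rho_{z_1}+z_2\rho_{z_2}>0$. At the remaining points of $\{\rho=1\}$ we have $\rho_{z_3}=\bar z_3\ne0$. The slices of $\Omega_L$ over the disc $|z_3|<1$ are complete Reinhardt domains, so $\Omega_L$ is connected. Thus $\Omega_L$ is a bounded pseudoconvex domain with smooth real-analytic boundary, and hence of finite type.

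We use \eqref{poly} and \eqref{J} with $\ell=1$ and $a=2$. For small $t>0$ choose $\omega\in\C$ with
$$|\omega|=1-t,\qquad|1-\omega|=t^{1/(16L)}.$$
This is possible since $t\le t^{1/(16L)}\le2-t$. Then $|\psi(\omega)|^2=t^{1/8}$. On the disc $W=\{|z_3-\omega|<t/2\}$ we have $1-|z_3|^2>t/2$ and $|\psi|^2\lesssim t^{1/8}$. For $0<\varepsilon<1$ put
$$E_1=\Delta(\varepsilon t^{1/4},\varepsilon t^{3/8})\times W,\qquad E_2=\Delta(\varepsilon t^{5/16},\varepsilon t^{1/4})\times W.$$
On both sets, every term of $\rho$ other than $|z_3|^2$ is $O(\varepsilon t)$. Fix $\varepsilon$ small, independently of $t$. Then $E_1$ and $E_2$ are polydiscs in $\Omega_L$ with center $c=(0,0,\omega)$. With $e=z_1$ we have $A\approx 1$ in Lemma \ref{two}, and
$$\mu(E_1)\approx t^{2+\frac58},\qquad\mu(E_2)\approx t^{2+\frac9{16}},\qquad I(E_1)\approx I(E_2)\approx t^{2+\frac78}.$$

Take $h=z_1\psi(z_3)(1-\bar\omega z_3)^{-2}$. Then $|\Lambda h|^2\approx t^{\frac18-4}$. Put $s=1-|z_3|^2$. Since $|\psi|\le2^L$, estimate \eqref{J} gives $|\psi|^2J(s/|\psi|^2)\lesssim s(1+\log\frac1s)$. The integral of $|1-\bar\omega z_3|^{-4}$ with respect to $\arg z_3$ is $O((s+t)^{-3})$. Therefore
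$$\|h\|_{L^2}^2\lesssim\int_0^1\frac{s\,(1+\log\frac1s)}{(s+t)^3}\,ds\lesssim\frac1t\log\frac1t,$$
and $Q\gtrsim1/\log\frac1t$. Applying Lemma \ref{two} to the two sets in both orders, we obtain
$$\|\PP\|_{L^p\to L^{p,\infty}}\gtrsim\frac{t^{-\frac1{16}|\frac12-\frac1p|}}{\log\frac1t}.$$
Letting $t\to0$ gives conclusion 1. Conclusion 2 follows as before.
\end{proof}

\begin{remark}\label{hext}
Give $z_1,z_2$ the weight $1/8$ and $z_3-1$ the weight $1$. Up to terms of weight greater than $1$, we have $\rho-1=2\re(z_3-1)+|z_1|^8+|z_2|^8$. So $\Omega_L$ is $h$-extendible at $(0,0,1)$, and hence at every boundary point. The preprint \cite[Theorem 1.5]{KR} asserts local $L^p$ estimates for $\PP$, $1<p<\infty$, on all bounded $h$-extendible domains. By a partition of unity these would give global estimates, so Theorem \ref{onepoint} shows that the assertion cannot hold in that generality.
\end{remark}

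\begin{proof}[Proof of Theorem \ref{loss}]
Take $m=a^2$ in Proposition \ref{family}. As $a\to\infty$ we have $1+\alpha\to n-1$ and $1+\beta\to1$. Under the hypothesis of part 1, the exponent in \eqref{growth} is therefore positive for large $a$. Fix such an $a$ and let $k\to\infty$.

For part 2, choose $s$ with $(n+1)(1-\frac2q)<s<1-\frac2r$. Let $\|f\|_{L^r}\le1$ and $u=\PP f$. H\"older's inequality gives $\int|f|^2\delta^{-s}d\mu\lesssim1$, so $\int|u|^2\delta^{-s}d\mu\lesssim1$ by Theorem \ref{known}. After a unitary change of coordinates, each $z\in\Omega$ is the center of a polydisc in $\Omega$ on which $\delta\approx\delta(z)$, with one radius comparable to $\delta(z)$ and the others to $\delta(z)^{1/2}$. The sub-mean value property gives $|u|^2\lesssim\delta^{s-n-1}$. Our choice of $s$ ensures $(s-n-1)(q-2)/2\ge-s$. Hence $|u|^q\lesssim|u|^2\delta^{-s}$, and integrating completes the proof.
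\end{proof}

\section{The Necessity of the $\Bp$ Condition}

In this section $\Omega$ is simple. The main task is to bound $K$ from below off the diagonal. We show that on small scales $K(z,z)$ is almost invariant under translation in the imaginary normal direction. Analytic continuation then carries the diagonal estimate off the diagonal. We start with a localization lemma of a classical kind, in which it matters that the coefficient of $K(z,z)^{1/2}$ is exactly one.

\begin{lemma}\label{local}
Let $U'\Subset U$ be Euclidean balls. There is $C$ such that for all holomorphic $v\in L^2(\Omega\cap U)$ and all $z\in\Omega\cap U'$,
$$|v(z)|\le\big(K(z,z)^{1/2}+C\big)\|v\|_{L^2(\Omega\cap U)}.$$
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{U'}$, and put $g=\chi v$. Then $|\PP g(z)|\le K(z,z)^{1/2}\|v\|_{L^2(\Omega\cap U)}$. Since $\bar\partial g=v\bar\partial\chi$, part 2 of Theorem \ref{known} gives $|v(z)-\PP g(z)|\le C\|v\|_{L^2(\Omega\cap U)}$.
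\end{proof}

For $\zeta\in b\Omega$ let $\nu(\zeta)\in\C^n$ be the inner unit normal, and write $\zeta_\lambda=\zeta+\lambda\nu(\zeta)$ for $\lambda\in\C$.

\begin{lemma}\label{shift}
Fix $0<\varepsilon<1$. Uniformly in $\zeta\in b\Omega$,
$$\lim_{r\to0^+}\frac{K(\zeta_{(2-\varepsilon)r},\zeta_{\varepsilon r})}{K(\zeta_r,\zeta_r)}=1.$$
\end{lemma}

\begin{proof}
Let $\zeta^j\to\zeta^*$ in $b\Omega$ and $r_j\to0^+$. It suffices to obtain the limit along a subsequence. Let $\mathbb H=\{\re\lambda>0\}$, and put
$$x_j(\lambda)=\zeta^j+r_j\lambda\,\nu(\zeta^j),\qquad F_j(\lambda,\eta)=\frac{K(x_j(\lambda),x_j(\bar\eta))}{K(x_j(1),x_j(1))}.$$
For $\lambda$ in a compact subset of $\mathbb H$ and $j$ large, we have $x_j(\lambda)\in\Omega$, $\delta(x_j(\lambda))\approx r_j$ and $d(x_j(\lambda),\zeta^j)\lesssim r_j$. By Theorem \ref{mcneal},
\begin{equation}\label{diag}
K(x_j(\lambda),x_j(\lambda))\approx V(\zeta^j,r_j)^{-1}\to\infty.
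\end{equation}
Since $|K(z,w)|^2\le K(z,z)K(w,w)$, the holomorphic functions $F_j$ are locally uniformly bounded. A subsequence converges to a holomorphic function $F$ on $\mathbb H\times\mathbb H$ with $F(1,1)=1$. Put $\Phi(\lambda)=F(\lambda,\bar\lambda)$.

We claim that $\Phi(\lambda+\tau)\le\Phi(\lambda)$ for $\lambda,\tau\in\mathbb H$. Because $i\nu(\zeta^*)$ is tangent to $b\Omega$, the vector $\tau\nu(\zeta^*)$ points strictly into $\Omega$. So there is a ball $U$ about $\zeta^*$, depending on $\tau$, such that
$$(\Omega\cap U)+r_j\tau\nu(\zeta^j)\subset\Omega\qquad\text{for large }j.$$
If $u\in A^2(\Omega)$ has norm one, then $v=u(\,\cdot+r_j\tau\nu(\zeta^j))$ has norm at most one in $L^2(\Omega\cap U)$. Apply Lemma \ref{local} to $v$ at $x_j(\lambda)$ and take the supremum over $u$. We get
$$K(x_j(\lambda+\tau),x_j(\lambda+\tau))^{1/2}\le K(x_j(\lambda),x_j(\lambda))^{1/2}+C,$$
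with $C$ independent of $j$. In view of \eqref{diag}, the claim follows.

By continuity the claim persists for $\re\tau=0$. Using it for both $\tau=iy$ and $\tau=-iy$ shows that $\Phi(1+iy)=\Phi(1)=1$ for real $y$. Thus $s\mapsto F(1+s,1-s)$, which is holomorphic on the strip $|\re s|<1$, equals $1$ on the imaginary axis. It is then identically $1$, and $s=1-\varepsilon$ gives the result.
\end{proof}

\begin{proposition}\label{nondeg}
There are $c,R_0>0$ with the following property. For each ball $B_1=B(\zeta,R)$ with $\zeta\in b\Omega$ and $R<R_0$, there is a ball $B_2$ with $\mu(B_2)\approx\mu(B_1)$ and
$$\re K(z,w)\ge\frac c{\mu(B_1)},\qquad z\in B_2,\ w\in B_1.$$
\end{proposition}

\begin{proof}
Let $0<\varepsilon<1$ and let $r$ be small. Put $x=\zeta_{\varepsilon r}$, $y=\zeta_{(2-\varepsilon)r}$, $B_1=B(\zeta,\varepsilon r)$ and $B_2=B(y,\varepsilon r)$. Until $\varepsilon$ is fixed, all constants are independent of it.

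By Theorem \ref{mcneal}, $d(y,\zeta)\approx r$ and $K(\zeta_r,\zeta_r)\ge4c_1/V(\zeta,r)$ for some $c_1>0$. For $z\in B_2$ and $w\in B_1$, the distances $d(z,y)$, $d(w,x)$ and $d(x,\zeta)$ are $O(\varepsilon r)$. If $\varepsilon$ is small, it follows that $d(y,w)\approx d(y,x)\approx r$. The smoothness estimate, Hermitian symmetry and doubling give
$$|K(z,w)-K(y,x)|\le|K(z,w)-K(y,w)|+|K(w,y)-K(x,y)|\le\frac{C\varepsilon^\kappa}{V(\zeta,r)}.$$
Fix $\varepsilon$ so small that also $C\varepsilon^\kappa\le c_1$. By Lemma \ref{shift}, $\re K(y,x)\ge2c_1/V(\zeta,r)$ for all $\zeta$ and all sufficiently small $r$. Hence $\re K(z,w)\ge c_1/V(\zeta,r)$. Now that $\varepsilon$ is fixed, doubling gives $V(\zeta,r)\approx\mu(B_1)\approx\mu(B_2)$. Take $r=R/\varepsilon$.
\end{proof}

The next lemma is a form of the standard testing argument used in \cite{Bek} and \cite[Theorem 4.2]{HWW1}. Let $\mathcal N=\|\PP\|_{L^p_\sigma\to L^{p,\infty}_\sigma}$.

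\begin{lemma}\label{test}
Let $D,E,F\subset\Omega$ have positive measure, and let $b>0$. Suppose there are unimodular constants $\theta_1,\theta_2$ with $\re(\theta_1K)\ge b$ on $E\times D$ and $\re(\theta_2K)\ge b$ on $D\times F$. Then
$$\sigma(E)^{1/p}\sigma'(F)^{1/p'}\le\frac{\mathcal N^2}{b^2\mu(D)}.$$
\end{lemma}

\begin{proof}
The function $f=\sigma'\chi_{F\cap\{\sigma'\le j\}}$ is bounded, and $\int f^p\sigma\,d\mu=\int f\,d\mu<\infty$. On $D$ we have $|\PP f|\ge b\int f\,d\mu$. So the weak type inequality gives $b\,\sigma(D)^{1/p}(\int f\,d\mu)^{1/p'}\le\mathcal N$. Letting $j\to\infty$, and arguing in the same way on $E\times D$, we find
$$b\,\sigma(D)^{1/p}\sigma'(F)^{1/p'}\le\mathcal N,\qquad b\,\sigma(E)^{1/p}\sigma'(D)^{1/p'}\le\mathcal N.$$
Multiply these and use H\"older's inequality $\mu(D)\le\sigma(D)^{1/p}\sigma'(D)^{1/p'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iff}]
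The implication $1\Rightarrow2$ is \cite[Theorems 2.11 and 2.12]{HWW1}, and $2\Rightarrow3\Rightarrow4$ is trivial. Assume $\mathcal N<\infty$. Both $4\Rightarrow1$ and \eqref{lower} follow once we prove
\begin{equation}\label{goal}
\sigma(B)^{1/p}\sigma'(B)^{1/p'}\lesssim\mathcal N^2\mu(B)
\end{equation}
for all $B=B(w,R)$ with $R>d(w,b\Omega)$. Such a ball lies in a ball of comparable measure centered on $b\Omega$, so we may assume $B=B(\zeta,R)$ with $\zeta\in b\Omega$.

If $R<R_0$, apply Lemma \ref{test} with $E=F=B$, with $D$ the ball $B_2$ of Proposition \ref{nondeg}, and with $b=c/\mu(B)$. This gives \eqref{goal}.

If $R\ge R_0$, then $\mu(B)\approx1$ by doubling, so it suffices to prove \eqref{goal} for $B=\Omega$. For each $x\in\overline\Omega$ the function $K(\cdot,x)$ is holomorphic on $\Omega$, by part 1 of Theorem \ref{known}. It is not identically zero. For $x\in\Omega$ this is because $K(x,x)>0$. For $x\in b\Omega$, take $\zeta=x$ in Proposition \ref{nondeg} and let $w\to x$ along the normal.

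Given $x,y\in\overline\Omega$, we can therefore find $z\in\Omega$ with $K(x,z)\ne0$ and $K(z,y)\ne0$. By continuity, Lemma \ref{test} applies to a small Euclidean ball $D$ about $z$ and to the parts in $\Omega$ of small neighborhoods $O$ of $x$ and $O'$ of $y$. Finitely many of the products $O\times O'$ cover $\overline\Omega\times\overline\Omega$, and none of these choices involves $\sigma$. By the Lebesgue number lemma, we can cover $\Omega$ by finitely many nonempty open subsets $G_i$ such that each $G_i\times G_j$ lies in one of the products. Then
$$\sigma(\Omega)^{1/p}\sigma'(\Omega)^{1/p'}\le\sum_{i,j}\sigma(G_i)^{1/p}\sigma'(G_j)^{1/p'}\lesssim\mathcal N^2.$$
This proves \eqref{goal}, and with it the integrability of $\sigma$ and $\sigma'$.

It remains to prove optimality. Suppose $K(x,y)=0$ with $x,y\in\Omega$; necessarily $x\ne y$. For large $T$, let $D_1$ and $D_2$ be the Euclidean balls of radius $1/T$ about $x$ and $y$, and let $D_0$ be the rest of $\Omega$. Let $\sigma$ equal $1$ on $D_0$, and let it be constant on each of $D_1,D_2$, with
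$$\sigma(D_1)^{1/p}=\sigma'(D_2)^{1/p'}=T.$$
Taking $B=\Omega$ shows that $[\sigma]_{\Bp}\gtrsim T^{2p}$.

We estimate the nine operators $\chi_{D_i}\PP\chi_{D_j}$ on $L^p_\sigma$. For $i=j=0$ the norm is $O(1)$, by the unweighted $L^p$ bound. In the other cases one variable stays in a fixed compact subset of $\Omega$, so $K$ is uniformly bounded on $D_i\times D_j$. By H\"older's inequality the norm is at most
$$\sigma(D_i)^{1/p}\sigma'(D_j)^{1/p'}\sup_{D_i\times D_j}|K|.$$
Since $\sigma\le1$ off $D_1$ and $\sigma'\le1$ off $D_2$, this is $O(T)$ when $(i,j)\ne(1,2)$. On $D_1\times D_2$ we have $|K|\lesssim1/T$, so it is $O(T)$ in that case too. Hence $\|\PP\|_{L^p_\sigma\to L^p_\sigma}\lesssim T\lesssim[\sigma]_{\Bp}^{1/(2p)}$, while $[\sigma]_{\Bp}\to\infty$ as $T\to\infty$.
\end{proof}

\section{Concluding Remarks}

The $\Bp$ condition describes the weighted behavior of $\PP$ completely on simple domains, and the hypothesis of simplicity cannot be weakened to finite type. Dimension three is the lowest in which this can fail, since finite type domains in $\C^2$ are simple.

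The obstruction is common among domains defined by monomials. Let $\phi(z_1,z_2)$ be a finite sum of squared moduli of nonconstant monomials, including a pure power of each variable. Suppose the Newton polygon of these monomials has a vertex $(a,b)$ with $a,b\ge1$ and $a\ne b$. The adjacent edges lie on lines $u_jx+v_jy=1$, $j=1,2$, and $u_1+v_1\ne u_2+v_2$ because $a\ne b$. The proof of Proposition \ref{family} applies to $\{\phi+|z_3|^2<1\}$, with $h=z_1^{a-1}z_2^{b-1}z_3^k$ and the polydiscs $\Delta(\varepsilon t^{u_j},\varepsilon t^{v_j})$. So $\PP$ is again bounded only for $p=2$. In Herbort's example the vertex is $(1,1)$, the two volumes are comparable, and the argument gives no information.

Two questions remain open here. We have not determined which weights make $\PP$ bounded on the domains of Section 3; for $p\neq2$ that class excludes the constants. Nor have we closed the gap between $n-1$ and $n+1$ in Theorem \ref{loss}. We expect $n-1$ to be the correct constant, as it is when $n=2$.

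\begin{thebibliography}{99}\small

\bibitem{Bar} D. Barrett, \emph{Irregularity of the Bergman projection on a smooth bounded domain in $\C^2$}, Ann. of Math. 119 (1984).

\bibitem{BS} D. Barrett and S. \c{S}ahuto\u{g}lu, \emph{Irregularity of the Bergman projection on worm domains in $\C^n$}, Michigan Math. J. 61 (2012).

\bibitem{Bek} D. B\'ekoll\`e, \emph{In\'egalit\'es \`a poids pour le projecteur de Bergman dans la boule unit\'e de $\C^n$}, Studia Math. 71 (1981/82).

\bibitem{BB} D. B\'ekoll\`e and A. Bonami, \emph{In\'egalit\'es \`a poids pour le noyau de Bergman}, C. R. Acad. Sci. Paris 286 (1978).

\bibitem{BC} B. Berndtsson and P. Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. 235 (2000).

\bibitem{Boas86} H. Boas, \emph{Counterexample to the Lu Qi-Keng conjecture}, Proc. Amer. Math. Soc. 97 (1986).

\bibitem{Boas87} H. Boas, \emph{Extension of Kerzman's theorem on differentiability of the Bergman kernel function}, Indiana Univ. Math. J. 36 (1987).

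\bibitem{Cat84} D. Catlin, \emph{Global regularity of the $\bar\partial$-Neumann problem}, Proc. Sympos. Pure Math. 41 (1984).

\bibitem{Cat87} D. Catlin, \emph{Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains}, Ann. of Math. 126 (1987).

\bibitem{Cat89} D. Catlin, \emph{Estimates of invariant metrics on pseudoconvex domains of dimension two}, Math. Z. 200 (1989).

\bibitem{CD} P. Charpentier and Y. Dupain, \emph{Estimates for the Bergman and Szeg\H{o} projections for pseudoconvex domains of finite type with locally diagonalizable Levi form}, Publ. Mat. 50 (2006).

\bibitem{CNSW} J. Chen, Z. Nieraeth, C. Stockdale and N. Wagner, \emph{Weak-type bounds for the Bergman projection with Bekoll\'e-Bonami weights}, arXiv:2507.22363.

\bibitem{DA} J. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. 115 (1982).

\bibitem{DF} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978).

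\bibitem{Dos} M. Dostani\'c, \emph{Unboundedness of the Bergman projections on $L^p$ spaces with exponential weights}, Proc. Edinb. Math. Soc. 47 (2004).

\bibitem{Du} Y.-H. Du, \emph{Failure of bounded $\bar\partial$-solvability on pseudoconvex domains of finite type}, arXiv:2611.03127.

\bibitem{GHK} C. Gan, B. Hu and I. Khan, \emph{Dyadic decomposition of convex domains of finite type and applications}, Math. Z. 301 (2022).

\bibitem{Her} G. Herbort, \emph{Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\C^3$ of finite type}, Manuscripta Math. 45 (1983).

\bibitem{Hor} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965).

\bibitem{HWW1} Z. Huo, N. Wagner and B. Wick, \emph{A B\'ekoll\`e-Bonami class of weights for certain pseudoconvex domains}, arXiv:2001.08302.

\bibitem{HWW2} Z. Huo, N. Wagner and B. Wick, \emph{Bekoll\'e-Bonami estimates on some pseudoconvex domains}, arXiv:2001.07868.

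\bibitem{Ker} N. Kerzman, \emph{The Bergman kernel function. Differentiability at the boundary}, Math. Ann. 195 (1972).

\bibitem{KR} T. V. Khanh and A. Raich, \emph{Local regularity of the Bergman projection on a class of pseudoconvex domains of finite type}, arXiv:1406.6532.

\bibitem{KN} J. J. Kohn and L. Nirenberg, \emph{Non-coercive boundary value problems}, Comm. Pure Appl. Math. 18 (1965).

\bibitem{Mc91} J. McNeal, \emph{Local geometry of decoupled pseudoconvex domains}, in Complex Analysis (Wuppertal), Aspects Math. E17, Vieweg, 1991.

\bibitem{Mc94a} J. McNeal, \emph{Estimates on the Bergman kernels of convex domains}, Adv. Math. 109 (1994).

\bibitem{Mc94b} J. McNeal, \emph{The Bergman projection as a singular integral operator}, J. Geom. Anal. 4 (1994).

\bibitem{NP} N. Nikolov and P. Pflug, \emph{Estimates for the Bergman kernel and metric of convex domains in $\C^n$}, Ann. Polon. Math. 81 (2003).

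\bibitem{RdF} J. L. Rubio de Francia, \emph{Factorization theory and $A_p$ weights}, Amer. J. Math. 106 (1984).

\bibitem{Sib} N. Sibony, \emph{Une classe de domaines pseudoconvexes}, Duke Math. J. 55 (1987).

\bibitem{Z13} Y. Zeytuncu, \emph{$L^p$ regularity of weighted Bergman projections}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{Zsurvey} Y. Zeytuncu, \emph{A survey of the $L^p$ regularity of the Bergman projection}, arXiv:2005.08311.

\end{thebibliography}
\end{document}
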